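\documentclass[11pt]{amsart}
\usepackage{amssymb,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\newcommand{\R}{\mathbb R}
\newcommand{\D}{\mathbb D}
\newcommand{\Sp}{\mathbb S}
\newcommand{\E}{\mathcal E}
\newcommand{\B}{\mathcal B}
\newcommand{\C}{\mathcal C}
\newcommand{\Hh}{\mathcal H}
\newcommand{\sm}{\smallsetminus}
\DeclareMathOperator{\Homeo}{Homeo}
\DeclareMathOperator{\Diff}{Diff}
\DeclareMathOperator{\Int}{int}
\DeclareMathOperator*{\colim}{colim}
\DeclareMathOperator*{\hocolim}{hocolim}

\title[Light bulb tricks and the Alexander trick]{From light bulb tricks to the Alexander trick: Contractible 4-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

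\begin{document}

\begin{abstract}
For a compact contractible topological 4-manifold $\Delta$, we show that the group $\Homeo_\partial(\Delta)$ is weakly contractible. This settles the last open dimension of the Alexander trick for homology spheres of Galatius and Randal-Williams. We prove a version for connected sums of $\Delta$ with 4-manifolds of arbitrary fundamental group, and deduce that every bundle of homology 3-spheres bounds a unique bundle of contractible 4-manifolds. The proof contracts families after adding copies of $\Sp^2\times\Sp^2$, and then removes these with the light bulb trick of Kosanovi\'c and Teichner.
\end{abstract}

\maketitle

\section{Introduction and main results}\label{sec:intro}

Freedman's disk embedding theorem led to the classification of simply connected topological 4-manifolds, and of their homeomorphisms up to isotopy. Much less is known about families with more parameters. One exception is the ball, for which Alexander's coning construction \cite{Ale} contracts the whole group $\Homeo_\partial(\D^d)$ of homeomorphisms fixing the boundary. Galatius and Randal-Williams \cite{GRW24} discovered that this group is weakly contractible for \emph{every} compact contractible manifold of dimension $d\geq6$, although there is no cone structure to use. Krannich and Kupers \cite[Thm.6.18]{KK} added $d=5$, and for $d\leq3$ there is only the ball. The case $d=4$, which motivated \cite{GRW24}, is left open in \cite[Sec.1.1]{GRW24} and again in \cite[Sec.1]{KMPW}. Our main result settles it.

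Manifolds are topological unless we say otherwise, and spaces of maps carry the compact-open topology.

\begin{theorem}\label{thm:main}
For every compact contractible 4-manifold $\Delta$, the group $\Homeo_\partial(\Delta)$ is weakly contractible.
\end{theorem}

The vanishing of $\pi_0$ goes back to Perron \cite{Per} and Quinn \cite{Qui}, see also \cite{GGHKP,OP}. We know of no earlier computation of a higher homotopy group of $\Homeo_\partial(\Delta)$ for any $\Delta\neq\D^4$. Theorem~\ref{thm:main} is the case $M=\Sp^4$ of the following statement, in which $\pi_1M$ is arbitrary.

\begin{theorem}\label{thm:sum}
Let $M$ be a compact, connected, orientable 4-manifold, possibly with boundary, and form the connected sum $M\#\Delta$ along a ball $B\subset\Int M$. Then extension by the identity is a weak equivalence
\[
\Homeo_\partial(M\sm\Int B)\longrightarrow\Homeo_\partial(M\#\Delta).
\]
\end{theorem}

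The proof builds on the approach of Kosanovi\'c and Teichner \cite{KT,KTspace} to Gabai's light bulb theorem \cite{Gab20}. They attach a 3-handle to a dual sphere in the boundary. This turns a disk into a half-disk, which can be retracted as in a trick of Cerf. No general position is involved, so the construction works for families of any dimension. We use it to show that a family which becomes trivial after adding $\Sp^2\times\Sp^2$ was already trivial. The rest of this introduction describes the families in question and the steps of the proof.

\subsection{Null embeddings of contractible manifolds}\label{sec:intro-null}
Fix $\Delta$ and let $\Sigma=\partial\Delta$. This is a homology 3-sphere, so $\pi_1\Sigma$ is a finitely generated perfect group. Let $K$ be a second copy of $\Delta$. The double $K\cup_\Sigma\Delta$ is a homotopy sphere, hence homeomorphic to $\Sp^4$ by \cite{Fre}. After deleting a point $\infty\in\Int\Delta$ we can choose coordinates such that
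\[
D\subset \Int K\subset K\subset K^+\subset\R^4,\qquad \R^4\sm\Int K=\Delta\sm\infty .
\]
Here $D$ is the closed unit ball, and $K^+=K\cup\Sigma\times[0,1)$ is obtained by adding an open collar.

A \emph{based manifold} is a connected, orientable 4-manifold $Q$ without boundary, together with an embedding $D\subset Q$ that extends over $\R^4$. It need not be compact. Embeddings between based manifolds, and isotopies of them, are always the identity on $D$.

\begin{defn}
For an embedding $e\colon K^+\hookrightarrow Q$ let $N_e=Q\sm e(\Int K)$, a manifold with boundary $\Sigma$. We call $e$ \emph{null} if $\pi_1\Sigma\to\pi_1N_e$ is trivial, and write $\E(Q)$ for the space of null embeddings.
\end{defn}

\begin{example}
Since $\Delta\sm\infty$ is simply connected, every embedding $\R^4\hookrightarrow Q$ restricts to a null embedding. These restrictions serve as basepoints of $\E(Q)$, see Section~\ref{sec:first}. On the other hand, the identity of $Q=K^+$ is not null unless $\pi_1\Sigma=1$.
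\end{example}

\begin{theorem}\label{thm:emb}
The space $\E(Q)$ is weakly contractible for every based manifold $Q$.
\end{theorem}

Theorem~\ref{thm:sum} follows from this by isotopy extension, see Section~\ref{sec:main-proofs}.

\subsection{An induction over all 4-manifolds}\label{sec:intro-induction}
We prove the following statement by induction on $k$.
\begin{enumerate}
\item[$(\mathrm C_k)$] The space $\E(Q)$ is $k$-connected for \emph{all} based manifolds $Q$.
\end{enumerate}
Even for $Q=\Sp^4$ the argument passes through complements of many surfaces, so we cannot restrict to good fundamental groups. The induction starts in Section~\ref{sec:null}.

\begin{prop}\label{prop:connected}
For $e\in\E(Q)$ the restriction $e|_K$ extends to an embedding $\R^4\hookrightarrow Q$. Consequently, $(\mathrm C_0)$ holds.
\end{prop}

The inductive step has three parts. In each of them $k\geq1$. By a \emph{surface} in $Q$ we mean a closed subset which is a locally flat 2-manifold without boundary and is disjoint from $D$. It may be noncompact, disconnected or empty.

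\begin{prop}\label{prop:onto}
Assume $(\mathrm C_{k-1})$. For every surface $Z$ in a based manifold $Q$, the map $\pi_k\E(Q\sm Z)\to\pi_k\E(Q)$ is surjective.
\end{prop}

A \emph{dual pair} $(S,G)$ in $Q$ is the image of $(\Sp^2\times pt,\ pt\times\Sp^2)$ under an embedding into $Q\sm D$ of a neighborhood of $\Sp^2\vee\Sp^2\subset\Sp^2\times\Sp^2$. Deleting $S\cup G$ replaces a connected summand $\Sp^2\times\Sp^2$ by a puncture. The next result is where the light bulb trick enters.

\begin{prop}\label{prop:destab}
Assume $(\mathrm C_{k-1})$. For every dual pair $(S,G)$ in a based manifold $Q$, the map $\pi_k\E(Q\sm(S\cup G))\to\pi_k\E(Q)$ is injective.
\end{prop}

Both are proven in Section~\ref{sec:surfaces}. They reduce the problem to based manifolds that are \emph{stable}, meaning that each compact subset is disjoint from some dual pair. We treat these in Section~\ref{sec:remaining}.

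\begin{prop}\label{prop:stable}
Assume $(\mathrm C_{k-1})$. If $Q$ is stable then $\pi_k\E(Q)=0$.
\end{prop}

\section{Further results and relations to other work}\label{sec:further}

\subsection{Application to families of homology 3-spheres}
By Freedman's work, every homology 3-sphere $\Sigma$ bounds a contractible 4-manifold $\Delta$, which is unique up to homeomorphism rel.\ boundary \cite{Fre,FQ}. We obtain the same statement with parameters.

\begin{cor}\label{cor:bundles}
Restriction $\Homeo(\Delta)\to\Homeo(\Sigma)$ is a weak equivalence. Hence every $\Sigma$-bundle over a CW complex is the fiberwise boundary of a $\Delta$-bundle, which is unique up to isomorphism rel.\ boundary.
\end{cor}
\begin{proof}
As in \cite[Sec.1.1]{GRW24}, restriction is a Serre fibration with fiber $\Homeo_\partial(\Delta)$, and it is onto by the uniqueness of $\Delta$. By Theorem~\ref{thm:main} it is a weak equivalence, and so is the induced map of classifying spaces.
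\end{proof}

\begin{example}
If $\Sigma$ is hyperbolic then $\Homeo(\Sigma)$ is weakly equivalent to the finite isometry group of $\Sigma$ \cite{Gab01,Hat}. The same now follows for $\Homeo(\Delta)$.
\end{example}

In particular, every group action on $\Sigma$ extends to a homotopy coherent action on $\Delta$ by homeomorphisms. Smooth extensions of this kind are obstructed by Kang, Park and Taniguchi \cite{KPT}.

\subsection{Earlier results and methods}
The two proofs in \cite{GRW24} work with smooth embeddings of $\Delta$ minus a ball, and reach homeomorphisms through smoothing theory. This route is closed in dimension four. Indeed, Krushkal, Mukherjee, Powell and Warren \cite{KMPW} show that $\Diff_\partial(\D^4)\to\Diff_\partial(\Delta)$ need not be surjective on components. For simply connected $M$, the components of the groups in Theorem~\ref{thm:sum} were computed by Orson and Powell \cite{OP}.

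Several of our ingredients are borrowed. Lemma~\ref{lem:LBT} is the handle cancellation of \cite[Sec.2 and Sec.5.4]{KT}, applied to $\E$ in place of $\Diff_\partial$. We do not need the Dax invariant. The resolution by parallel 2-handles in Section~\ref{sec:remaining} is modeled on \cite{GRW17} and on the second proof in \cite{GRW24}, with disjointness coming from the Norman trick \cite{Nor}. Improving the fundamental group of a complement by finger moves is due to Casson \cite{Cas}. The use of Milnor's nilpotent link groups \cite{Mil} and of $\pi_1$-null disks follows Freedman and Teichner \cite{FT}, see also \cite{KQ}. For compact manifolds with good fundamental group, Proposition~\ref{prop:connected} is a standard consequence of the $s$-cobordism theorem.

\subsection{Key inputs from 4-manifolds and spaces of embeddings}\label{sec:inputs}
A connected 4-manifold is smoothable away from a point, and locally flat submanifolds have normal bundles and can be made transverse \cite[Sec.8.2, 9.3, 9.5]{FQ}. We therefore use general position, tubing and finger moves as in the smooth category. We also use that a compact, simply connected, 5-dimensional $h$-cobordism rel.\ boundary is a product \cite[Thm.7.1A]{FQ}.

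If $Z$ is a surface in a connected 4-manifold $N$, then $N\sm Z$ is connected and $\pi_1(N\sm Z)\to\pi_1N$ is onto. The kernel is normally generated by one meridian for each component of $Z$. Now let $Y\subset N$ be closed, and let $\alpha$ be an arc that meets $Y$ only in its endpoints, near which $Y$ is a locally flat surface. The \emph{finger move} along $\alpha$ pushes one of these sheets through the other, inside a thin neighborhood of $\alpha$. Its effect on $\pi_1(N\sm Y)$ is to make the two meridians joined by $\alpha$ commute \cite[Lecture I]{Cas}.

A \emph{grope of height two} consists of a compact oriented \emph{bottom surface} with one boundary circle, and further such surfaces attached along a symplectic basis of curves. Symplectic bases of the upper surfaces are called \emph{tips}, and attaching disks to them gives a \emph{capped grope}. It is thickened by taking a regular neighborhood of the standard model in $\R^3$, times an interval. A \emph{proper immersion} of this thickening may have plumbings among the caps, and no other singularities. We need the following form of the disk embedding theorem, due to Cha and Powell \cite[Sec.3, Thm.3.4]{CP}.

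\begin{theorem}\label{thm:CP}
Let $N$ be a compact oriented 4-manifold containing finitely many disjoint, properly immersed capped gropes of height two, with boundary circles in $\partial N$. Let $\Theta_a$ be their bottom surfaces and $\nu_a$ their regular neighborhoods. Suppose that for each $a$ the image of
\[
\pi_1(\nu_a\sm\Theta_a)\longrightarrow\pi_1\big(N\sm\textstyle\bigcup_b\Theta_b\big)
\]
is a good group, for example a cyclic one. Then the framed boundary circles bound disjoint flat disks in $N$.
\end{theorem}

Next comes isotopy extension with parameters, see \cite[Thm.5.1]{EK} and \cite[Thm.6.5]{Sie}.

\begin{theorem}\label{thm:IET}
Let $f_x\colon O\to Q$ be a continuous family of open embeddings of manifolds without boundary, parametrized by a ball with basepoint $x_0$. For every compact $A\subset O$ there is a continuous family of compactly supported homeomorphisms $h_x$ of $Q$, with $h_{x_0}=\mathrm{Id}$ and $h_xf_{x_0}=f_x$ on $A$.
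\end{theorem}

Finally, we use the microfibration lemma of Weiss \cite[Lem.2.2]{Wei}, combined with \cite[Prop.2.8]{GRW18}.

\begin{theorem}\label{thm:micro}
Let $P$ be a Hausdorff space and $I$ a set. Suppose we are given open sets $U_\sigma\subset P$ for all finite nonempty $\sigma\subset I$, with $U_\sigma\subset U_\tau$ whenever $\tau\subset\sigma$. Assume that the simplicial complex $\C_x=\{\sigma: x\in U_\sigma\}$ is contractible for each $x\in P$. Then
\[
\hocolim_\sigma U_\sigma=\Big(\coprod_\sigma U_\sigma\times|\sigma|\Big)\Big/{\sim}\ \longrightarrow\ P
\]
is a Serre fibration with fibers $|\C_x|$. In particular, it is a weak equivalence, and it has a section if $P$ is a sphere.
\end{theorem}

\section{Spaces of null embeddings}\label{sec:null}

\subsection{Basepoints and open subsets}\label{sec:first}
Let $\B(Q)$ be the space of embeddings $\R^4\hookrightarrow Q$, and $r\colon\B(Q)\to\E(Q)$ the restriction map. A connected open set $O\subset Q$ containing $D$ is again a based manifold, and we put
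\[
U(O)=\{e\in\E(Q): e(K)\subset O\text{ and }\pi_1\Sigma\to\pi_1(O\sm e(\Int K))\text{ is trivial}\}.
\]

\begin{lemma}\label{lem:collars}\mbox{}
\begin{enumerate}
\item The space $\B(Q)$ is weakly contractible. So is the space of embeddings $K^+\hookrightarrow Q$ that agree on $K$ with a given one.
\item The set $U(O)$ is open in $\E(Q)$, and $\E(O)\hookrightarrow U(O)$ is a weak equivalence.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) Both are nonempty spaces of open collars $Y\times[0,\infty)\hookrightarrow N$ on a compact boundary $Y=\partial N$. A compact family of collars can be shrunk into the image of a fixed one, and so becomes a family of self-embeddings of $Y\times[0,\infty)$. Conjugate these by translation by $s$ and extend by the identity on $Y\times[0,s]$. As $s\to\infty$ the family converges to the identity.

(2) Let $e\in U(O)$. For small $s>0$ we have $e(\Sigma\times[0,s])\subset O$, and generators of $\pi_1e(\Sigma\times s)$ bound singular disks in $O\sm e(K)$. If $e'$ is close to $e$, then $e'(K)$ misses these disks, as well as a short homotopy between $e$ and $e'$ on $\Sigma\times s$. Hence $e'\in U(O)$. Shrinking the collar of $K^+$ moves any compact subset of $U(O)$ into $\E(O)$ and preserves $\E(O)$, which gives the second claim.
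\end{proof}

By (1) the mapping cone of $r$ is weakly equivalent to $\E(Q)$, and we use its cone point as the basepoint for $\pi_k\E(Q)$. Embeddings of based manifolds then induce pointed maps, and isotopies induce pointed homotopies. In particular, an embedding that is isotopic to a homeomorphism induces isomorphisms on all $\pi_k\E$.

\subsection{Disks with trivial double point loops}
In this subsection $N$ is a smooth, connected, orientable 4-manifold with $\partial N=\Sigma$, such that $\pi_1\Sigma\to\pi_1N$ is trivial. An open subset of $N$ is \emph{$\pi_1$-null} if each loop in it is null homotopic in $N$.

\begin{lemma}\label{lem:null-disks}
For each $n$ there are disjoint handlebodies $H_1,\dots,H_n\subset\Sigma$ and normal subgroups $R_a\trianglelefteq\pi_1H_a$, each mapping onto $\pi_1\Sigma$, with the following property. Given finitely many loops in each $\Int H_a$ that represent elements of $R_a$, there are disjoint $\pi_1$-null open sets $V_a\supset H_a$ in $N$ such that the loops in $H_a$ are null homotopic in $V_a$.
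\end{lemma}
\begin{proof}
Choose disjoint handlebodies with $\pi_1H_a\to\pi_1\Sigma$ onto, and a collar $\Sigma\times[0,1]\subset N$. In each $H_a\times1$ take a link representing free generators. These links bound generically immersed disks outside the collar. Thickening the disks gives an immersion
\[
j\colon X=X_1\sqcup\dots\sqcup X_n\longrightarrow N,\qquad X_a=H_a\times[0,1]\ \cup\ \text{2-handles},
\]
and each $X_a$ is simply connected. For each double point $p$ there are two boxes $\Pi_p^+,\Pi_p^-\cong\D^2\times\D^2$ in $X$, the parts of 2-handles lying over small disks in their cores. All these boxes are disjoint. The map $j$ identifies $(x,y)\in\Pi_p^+$ with $(y,x)\in\Pi_p^-$, and makes no other identifications. Let
\[
o_p=\D^2\times0\subset\Pi_p^+,\qquad c_p=0\times\D^2\subset\Pi_p^-,
\]
so that $j(o_p)=j(c_p)$, and $c_p$ is a neat disk in $X$.

The group $\pi_1(X_a\sm\bigcup c_p)$ is finitely generated, and normally generated by the meridians $m_p$ of those $c_p$ that lie in $X_a$. Impose all relations $[m_p,gm_pg^{-1}]=1$. The quotient is a product of finitely many abelian normal subgroups, so it is nilpotent by Fitting's theorem. It is therefore finitely presented, and finitely many of the relations suffice. We realize them by finger moves of each $c_p$ with itself. The guiding arcs can avoid all $\Pi_q^+$, since these are tubular neighborhoods of disks. We obtain pairwise disjoint immersed disks $c'_p\subset X\sm\bigcup\Pi_q^+$ with $\partial c_p'=\partial c_p$, such that each $\pi_1(X_a\sm\bigcup c'_p)$ is nilpotent. Define
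\[
R_a=\ker\big(\pi_1H_a\to\pi_1(X_a\sm\textstyle\bigcup c'_p)\big).
\]
This contains a term of the lower central series of $\pi_1H_a$, so it maps onto the perfect group $\pi_1\Sigma$.

Each given loop in $H_a$ bounds a map $f\colon\D^2\to X_a\sm\bigcup c'_p$. Make $f$ transverse to the cocores $0\times\D^2\subset\Pi_q^+$. After a further homotopy, $f^{-1}(\Pi_q^+)$ is a finite union of disjoint disks, each mapped homeomorphically onto $o_q$. On each of these disks we replace $jf$ by the immersed disk $j(c'_q)$, which has the same boundary. The new null homotopies lie in the compact set
\[
P_a=j(P_a^0)\ \cup\bigcup_{\Pi_q^+\subset X_a}j(c_q'),
\]
where $P_a^0\subset X_a$ is the union of $H_a$ and the images of the unchanged parts of the maps $f$.

The set $P_a^0$ misses all $c_p'$ and meets $\Pi_q^+$ at most in $\partial o_q$. Hence $j$ is injective on $\bigcup_aP_a^0$, and also on $\bigcup_qc_q'$. Moreover, $j(P_a^0)$ meets $j(c'_q)$ only if $\Pi_q^+\subset X_a$, and then only in the circle $j(\partial o_q)$. In particular, the $P_a$ are pairwise disjoint.

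We claim that the universal cover $\widetilde N\to N$ has a section over $P_a$. A lift of $j|_{X_a}$ defines one over $j(P_a^0)$. If $\Pi_q^+\subset X_a$ and $c_q'\subset X_b$, choose the lift of $j|_{X_b}$ that agrees on $\partial c_q$ with the first lift on $\partial o_q$. It defines a section over $j(c_q')$, and these sections agree on overlaps. A section over a compact set extends to a neighborhood, so small neighborhoods $V_a$ of the $P_a$ are disjoint and $\pi_1$-null.
\end{proof}

\begin{lemma}\label{lem:slice}
There is a link in $\Sigma$ whose components normally generate $\pi_1\Sigma$ and bound disjoint flat disks in $N$.
\end{lemma}
\begin{proof}
Let $\gamma_1,\dots,\gamma_n$ generate $\pi_1\Sigma$, and take $H_a$ and $R_a$ from Lemma~\ref{lem:null-disks}. Since $\pi_1\Sigma$ is perfect, $\gamma_a$ lifts to the second derived subgroup of $R_a$. So there is a map of a grope of height two to $H_a$, whose boundary represents $\gamma_a$ and whose tips represent elements of $R_a$.

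The 3-dimensional thickening $J_a$ of this grope is a boundary connected sum of solid tori, with the tips as longitudes. Since $J_a$ has a 1-dimensional spine, we can homotope our map to an embedding $J_a\subset\Int H_a$. By Lemma~\ref{lem:null-disks}, the cores of the solid tori bound generically immersed disks in disjoint $\pi_1$-null sets $V_a$. We twist the embedding of each solid torus until its longitude gives the framing induced by the corresponding disk. This changes neither the cores nor any homotopy class.

Let $N'=\Sigma\times[-1,0]\cup N$, which is homeomorphic to $N$. The union of $J_a\times[-1,0]$ with the thickened disks is a properly immersed capped grope of height two in $N'$, and these are disjoint for different $a$. The boundary circle lies in $\Sigma\times\{-1\}$. The bottom surface $\Theta_a$ consists of a vertical annulus and a surface in $\Sigma\times\{-\frac12\}$.

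Up to homotopy, $\nu_a\sm\Theta_a$ is the union of the normal circle bundle of $\Theta_a$ with a copy of the capped grope, pushed above level $-\frac12$ and glued along a section. So its fundamental group is generated by one meridian of $\Theta_a$ and by loops in $H_a\times(-\frac12,0]\cup V_a$. These loops are null homotopic in $\Sigma\times(-\frac12,0]\cup N$, which misses all $\Theta_b$. Thus the images in Theorem~\ref{thm:CP} are cyclic. We conclude by applying that theorem in a compact submanifold containing the gropes and the finitely many null homotopies just used.
\end{proof}

\subsection{Null embeddings extend to balls}
\begin{proof}[Proof of Proposition~\ref{prop:connected}]
Identify $K$ with $e(K)$. Smooth $N_e$ away from an interior point and apply Lemma~\ref{lem:slice}. A collar of $\Sigma$ together with the thickened disks is a compact, simply connected submanifold $Y\subset N_e$. Put $\widehat Y=K\cup Y$ and
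\[
W=(\widehat Y\sm\Int D)\times[0,1].
\]
Then $\partial W$ is the union, along their common boundary, of $Y\times0$ and
\[
Y'=(K\sm\Int D)\times0\ \cup\ \partial D\times[0,1]\ \cup\ (\widehat Y\sm\Int D)\times1\ \cup\ \partial\widehat Y\times[0,1].
\]
The manifolds $W$, $Y$ and $Y'$ are simply connected. Since $K$ is contractible, $K\sm\Int D$ is a homology cobordism between $\Sigma$ and $\partial D$. By excision, $Y\times 0\to W$ and $(\widehat Y\sm\Int D)\times1\to Y'$ are homology equivalences, and hence so is $Y'\to W$. Thus $W$ is an $h$-cobordism rel.\ boundary, and $Y\cong Y'$ rel.\ boundary.

Now $Y'$ contains $K\sm D$, which is homeomorphic to $\Delta\sm\infty$ rel.\ $\Sigma$. So $e|_K$ extends to an embedding $d$ of $K\cup(\Delta\sm\infty)=\R^4$. By Lemma~\ref{lem:collars}(1), $e$ is joined to $r(d)$ by a path in $\E(Q)$, and $\B(Q)$ is path connected. This proves $(\mathrm C_0)$.
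\end{proof}

\section{Complements of surfaces and the light bulb trick}\label{sec:surfaces}

\subsection{Finger moves and perfect groups}
The surfaces in this section are not assumed to be transverse to one another.

\begin{lemma}\label{lem:finger}
Let $Z$ be a surface and $Y$ a finite union of surfaces in $Q$, and let $e\in U(Q\sm Y)\cap U(Q\sm Z)$. Then an isotopy with compact support in $Q\sm e(K)$ takes $Z$ to a surface $Z'$ with $e\in U(Q\sm(Y\cup Z'))$.

If moreover $e\in U(Q\sm(Y_i\cup Z))$ for finitely many other such unions $Y_i$, we can arrange that $e\in U(Q\sm(Y_i\cup Z'))$ for all $i$.
\end{lemma}
\begin{proof}
Let $\Gamma=\pi_1(N_e\sm(Y\cup Z))$, and let $\Gamma_Z$ and $\Gamma_Y$ be the kernels of the maps from $\Gamma$ to $\pi_1(N_e\sm Y)$ and to $\pi_1(N_e\sm Z)$, respectively. Then $\Gamma_Z$ is normally generated by meridians at points of $Z\sm Y$.

Call a point of $Y$ \emph{regular} if $Y$ is a single locally flat sheet near it. Regular points are dense in each of the surfaces making up $Y$. Indeed, remove from one of them the frontiers of its intersections with the others, which are nowhere dense. Near a remaining point, each other surface is either absent or, by invariance of domain, equal to the given one. Deleting the surfaces one at a time, we see that $\Gamma_Y$ is normally generated by meridians at regular points of $Y\sm Z$.

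By assumption, the image $\Gamma_0\leq\Gamma$ of $\pi_1\Sigma$ lies in both kernels. It is perfect, so
\[
\Gamma_0=[\Gamma_0,\Gamma_0]\leq[\Gamma_Z,\Gamma_Y].
\]
The group on the right is normally generated by commutators of a conjugate of a meridian of $Z$ with a conjugate of a meridian of $Y$. As $\Gamma_0$ is finitely generated, it lies in the normal closure of finitely many of these. We kill them by finger moves of $Z$ through $Y$ along disjoint arcs in $\Int N_e$. Each such move is an isotopy of $Z$, and the first claim follows.

For the second claim, choose null homotopies of generators of $\pi_1\Sigma$ in each $N_e\sm(Y_i\cup Z)$. By general position they miss the guiding arcs, so they survive if the fingers are thin.
\end{proof}

\subsection{A presentation of the first possibly nonzero homotopy group}
Fix a surface $Z\subset Q$, and let $I_Z$ be the set of its images under compactly supported ambient isotopies. For a finite nonempty subset $\sigma\subset I_Z$ write $Z_\sigma$ for the union of its members. Inclusions $\tau\subset\sigma$ induce maps $\E(Q\sm Z_\sigma)\to\E(Q\sm Z_\tau)$.

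\begin{prop}\label{prop:colim}
Assume $(\mathrm C_{k-1})$. Then the natural map
\[
\colim_\sigma\ \pi_k\E(Q\sm Z_\sigma)\longrightarrow\pi_k\E(Q)
\]
is an isomorphism. The colimit is taken in groups if $k=1$, and in abelian groups if $k\geq2$.
\end{prop}
\begin{proof}
We apply Theorem~\ref{thm:micro} to the open sets $U_\sigma=U(Q\sm Z_\sigma)$ of $\E(Q)$. Let $e\in\E(Q)$, and let $\Lambda\subset\C_e$ be a finite subcomplex, possibly empty. Choose $d\in\B(Q\sm Z)$. By $(\mathrm C_0)$ and Theorem~\ref{thm:IET} there is an ambient isotopy ending in a homeomorphism $h$ with $hd=e$ on $K$. Then $hZ$ is a vertex of $\C_e$.

Starting from $hZ$, apply Lemma~\ref{lem:finger} with $Y=Z_\sigma$ for each simplex $\sigma$ of $\Lambda$ in turn, keeping what has been achieved for the earlier ones. This produces a vertex $Z'$ with $\sigma\cup\{Z'\}\in\C_e$ for all $\sigma\in\Lambda$. So every finite subcomplex lies in the star of a vertex, and $\C_e$ is contractible. Together with Lemma~\ref{lem:collars}(2) we get a weak equivalence
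\[
\hocolim_\sigma\E(Q\sm Z_\sigma)\longrightarrow\E(Q).
\]
Replace all spaces by the pointed models from Section~\ref{sec:first}. The indexing poset has contractible nerve, so we may use the pointed homotopy colimit. All spaces in the diagram are $(k-1)$-connected by assumption. For such a diagram, $\pi_k$ of the pointed homotopy colimit is the colimit of the groups $\pi_k$, by the theorems of van Kampen for $k=1$ and Hurewicz for $k\geq2$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:onto}]
By Proposition~\ref{prop:colim}, the images of the groups $\pi_k\E(Q\sm hZ)$, for $hZ\in I_Z$, generate $\pi_k\E(Q)$. The homeomorphism $h\colon Q\sm Z\to Q\sm hZ$ is isotopic in $Q$ to the inclusion. So all these images equal the image of $\pi_k\E(Q\sm Z)$.
\end{proof}

\subsection{Removing a dual pair}
The next lemma needs no inductive hypothesis. Note that $(G,S)$ is a dual pair whenever $(S,G)$ is.

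\begin{lemma}[Light bulb trick]\label{lem:LBT}
For a dual pair $(S,G)$ in $Q$, the map $\pi_k\E(Q\sm(S\cup G))\to\pi_k\E(Q\sm G)$ is injective for all $k$.
\end{lemma}
\begin{proof}
Let $M=Q\sm\nu G$ be the complement of an open tubular neighborhood. Then $S\cap M$ is a neat disk, and a parallel copy of $G$ in $\partial M$ meets its boundary transversely in one point. Following \cite[Sec.2]{KT}, attach a 3-handle to this sphere and call the result $M_G$.

Let $M'\subset M$ be the exterior of the disk. Then $M$ is $M'$ with a 2-handle attached, and the 3-handle cancels this 2-handle. Their union is a ball, attached to $M'$ along a 3-ball. So the composite $M'\subset M\subset M_G$ is isotopic to a homeomorphism, by an isotopy fixing $D$. Therefore
\[
\pi_k\E(\Int M')\longrightarrow\pi_k\E(\Int M)\longrightarrow\pi_k\E(\Int M_G)
\]
is an isomorphism, and the first map is injective. This is the map in the statement, because $\Int M'\subset Q\sm(S\cup G)$ and $\Int M\subset Q\sm G$ only add collars.
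\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:destab}]
By Lemma~\ref{lem:LBT} for the pair $(G,S)$, it suffices to show that $\pi_k\E(Q\sm S)\to\pi_k\E(Q)$ is injective. For a finite union of surfaces $Y$ abbreviate $F(Y)=\pi_k\E(Q\sm Y)$. If $Z$ is another surface, then $Z\sm Y$ is a surface in $Q\sm Y$. So Proposition~\ref{prop:onto} shows that
\begin{equation}\label{eq:onto}
F(Y\cup Z)\longrightarrow F(Y)\quad\text{is always surjective.}
\end{equation}

For $S_0,S_1\in I_S$ write $S_0\sim S_1$ if the two maps $F(S_0\cup S_1)\to F(S_i)$ have the same kernel. By \eqref{eq:onto} this can be tested on $F(S_0\cup S_1\cup Y)$ for any finite union of surfaces $Y$. Taking for $Y$ a third sphere shows that $\sim$ is an equivalence relation.

\emph{Step 1: spheres with a common dual are equivalent.} Suppose that $(S_0,G_0)$ and $(S_1,G_0)$ are dual pairs. By Lemma~\ref{lem:LBT}, both maps
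\[
F(S_i)\longleftarrow F(S_i\cup G_0)\longrightarrow F(G_0)
\]
are injective. Hence $F(S_0\cup S_1\cup G_0)\to F(S_i)$ has the same kernel as $F(S_0\cup S_1\cup G_0)\to F(G_0)$. The latter does not depend on $i$.

\emph{Step 2: all members of $I_S$ are equivalent.} Let $h_s$ be an ambient isotopy. Let $G'$ be a parallel copy of $G$, so that $G\cap G'=\emptyset$ and $(S,G')$ is a dual pair. For small $s$, Theorem~\ref{thm:IET} applied in $Q\sm(G'\cup D)$ gives an ambient isotopy $g_s$ that fixes $G'\cup D$ and agrees with $h_s$ on $G$. Then $G'$ is a common dual of $S$ and $g_sS$, while $h_sG=g_sG$ is a common dual of $g_sS$ and $h_sS$. So $S\sim h_sS$ for small $s$. The same argument applies near any time $s_0$, using the images of $S,G,G'$ under $h_{s_0}$. Thus the class of $h_sS$ is locally constant in $s$, and hence constant.

\emph{Step 3: a left inverse.} For finite nonempty $\sigma\subset I_S$, Step 2 says that the surjections $F(S_\sigma)\to F(S')$, for $S'\in\sigma$, all have the same kernel. Let $\overline F_\sigma$ be the quotient by it. For $\tau\subset\sigma$ the induced map $\overline F_\sigma\to\overline F_\tau$ is an isomorphism. The composites
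\[
F(S_\sigma)\longrightarrow\overline F_\sigma\xleftarrow{\ \cong\ }\overline F_{\sigma\cup\{S\}}\xrightarrow{\ \cong\ }F(S)
\]
are compatible with inclusions of the sets $\sigma$, and for $\sigma=\{S\}$ we get the identity. By Proposition~\ref{prop:colim} they define a left inverse of $F(S)\to\pi_k\E(Q)$.
\end{proof}

\section{Remaining proofs}\label{sec:remaining}

\subsection{Systems of disks in stable manifolds}
Let $Q$ be stable and $e_0\in\E(Q)$. A link representing generators of $\pi_1\Sigma$ bounds $n$ generically immersed disks in $N_{e_0}$. Choose disjoint dual pairs $(S_a,G_a)$, $1\leq a\leq n$, away from these disks and from $e_0(K)$, and tube the $a$-th disk into $S_a$. It then has the dual $G_a$, and the Norman trick removes all double points by tubing into parallel copies of the $G_a$.

Let $T$ be a disjoint union of $n$ disks. We have found an embedding $T\times\D^2\hookrightarrow N_{e_0}$ that meets the boundary in a thickened link
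\[
\partial T\times\D^2\subset\Sigma ,
\]
which normally generates $\pi_1\Sigma$. We fix this thickened link from now on.

\begin{defn}
Let $e\in\E(Q)$, and let $V\subset\Int\D^2$ be an open round disk with center $x$. A \emph{system for $e$ at $x$} is an embedding $\varphi\colon T\times V\hookrightarrow N_e$ which equals $e$ on $\partial T\times V$ and sends the rest to the interior. Its \emph{core} is $\varphi(T\times x)$.
\end{defn}

By $(\mathrm C_0)$ and Theorem~\ref{thm:IET}, systems exist for every $e$ and every $x$.

\begin{lemma}\label{lem:systems}
Let $\C$ be a simplicial complex whose vertices are labeled by systems for $e$, with each system occurring at least once. Suppose that a finite set of vertices spans a simplex exactly if the cores are pairwise disjoint. Then $\C$ is contractible.
\end{lemma}
\begin{proof}
Consider a finite subcomplex, with cores $T_1,\dots,T_m$. Call cores $T_1',\dots,T'_m$ a \emph{replacement} if $T_i'\cap T_i=\emptyset$ for all $i$, and if $T_i\cap T_j=\emptyset$ implies that $T_i'$ misses both $T_j$ and $T_j'$. In this case $T_i\mapsto T_i'$ defines a simplicial map that is contiguous, and so homotopic, to the inclusion.

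Close parallel copies of the $T_i$, at distinct points of $\Int\D^2$, form a replacement. This remains true after a small isotopy of their interiors. So we may assume that the $T_i$ have disjoint boundaries and are in general position. Choose a second such replacement $T_i''$ and one more core $T_*$, so that all of $T_i$, $T_i''$ and $T_*$ have disjoint boundaries and are in general position.

Since $Q$ is stable, there are $n$ disjoint dual pairs $(S_a,G_a)$ away from all these cores and from $e(K)$. Tube the $a$-th component of $T_*$ into $S_a$, along an arc missing all other surfaces. Now $G_a$ meets this component in one point, and meets no other disk.

We remove each point of $T_i''\cap T_*$ by the Norman trick, tubing $T_i''$ along an arc in $T_*$ into a parallel copy of the relevant $G_a$. We use a separate copy for each point, and disjoint arcs which avoid all other intersection points on $T_*$. The resulting disks $T_i'$ are embedded and miss $T_*$. They satisfy $T_i'\cap T_j=T_i''\cap T_j$ for all $j$, and $T_i'\cap T_j'=T_i''\cap T_j''$ for $j\neq i$.

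In both tubing operations we added to a disk mutually disjoint spheres of square zero that were disjoint from it. So the relative Euler numbers are unchanged, the boundary framings extend, and $T_*$ and the $T_i'$ are cores of systems. Thus the $T_i'$ form a replacement lying in the star of $T_*$, and the inclusion of our subcomplex is null homotopic.
\end{proof}

\subsection{Contracting families in stable manifolds}
We will extend a family of embeddings of $K$ locally over 2-handles, and then contract $K$ inside these fixed handlebodies.

\begin{proof}[Proof of Proposition~\ref{prop:stable}]
Let $e_t\in\E(Q)$ be a continuous family, $t\in\Sp^k$.

\emph{Step 1: choosing 2-handles.} Let $I$ be the set of all continuous families $\varphi_t\colon T\times V\hookrightarrow Q$ of systems for $e_t$, where $V$ is independent of $t$, and $t$ ranges over some open subset of $\Sp^k$. For $\sigma\subset I$ let $U_\sigma\subset\Sp^k$ be the open set on which all members of $\sigma$ are defined and have pairwise disjoint cores. By Theorem~\ref{thm:IET}, each system for $e_t$ extends to such a family. So the complexes $\C_t$ are contractible by Lemma~\ref{lem:systems}.

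Theorem~\ref{thm:micro} now gives a continuous map $\psi$ from $\Sp^k$ to a finite complex with vertices in $I$, such that $\psi(t)\in|\C_t|$ for all $t$. Pushing $\psi$ off the interiors of simplices of dimension greater than $k$ preserves this property, so we may assume that it lands in the $k$-skeleton. Next replace the barycentric coordinates $\psi_i$ by $\max(\psi_i-\frac1{k+2},0)$, and normalize. Let $A_\sigma$ be the closure of the set of those $t$ for which the new $\psi(t)$ lies in the open simplex $\sigma$. The old coordinates $\psi_i$, $i\in\sigma$, are positive on $A_\sigma$. Hence
\[
A_\sigma\subset U_\sigma\qquad\text{and}\qquad\psi(A_\sigma)\subset|\sigma| .
\]
Let $\Lambda$ be the finite complex generated by the $\sigma$ with $A_\sigma\neq\emptyset$. It has dimension at most $k$.

A vertex $i$ of $\Lambda$ is a family $\varphi_{i,t}$ of systems at a point $x_i$. By compactness, there are small round disks $V_i$ about $x_i$ such that for $t\in A_\sigma$ the sets $\varphi_{i,t}(T\times\overline V_i)$, $i\in\sigma$, are defined and pairwise disjoint. Let $X$ be the interior of $K\cup(T\times\D^2)$, with handles attached along our fixed link. For $\sigma\in\Lambda$ consider the open subset
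\[
X_\sigma=\Int K\ \cup\ \bigcup_{i\in\sigma}T\times V_i\ \subset X .
\]
These are based manifolds. For $t\in A_\sigma$ the maps $e_t$ and $\varphi_{i,t}$ combine to embeddings $E_{\sigma,t}\colon X_\sigma\hookrightarrow Q$, continuous in $t$.

\emph{Step 2: the maps $\pi_k\E(X_\sigma)\to\pi_k\E(X)$ are isomorphisms.} Pick $i\in\sigma$ and consider
\[
\pi_k\E(X_{\{i\}})\longrightarrow\pi_k\E(X_\sigma)\longrightarrow\pi_k\E(X).
\]
Widening the handles isotopes $X_{\{i\}}\subset X$ to a homeomorphism, so the composite is an isomorphism. The cocores of the handles $T\times V_j$, for $j\in\sigma\sm\{i\}$, form a surface in $X_\sigma$ whose complement can be isotoped into $X_{\{i\}}$. So the first map is onto by Proposition~\ref{prop:onto}, and both maps are isomorphisms.

\emph{Step 3: contracting inside the handlebodies.} Pushing along a collar of $\Sigma$ gives an isotopy $\iota_s\colon K^+\hookrightarrow K^+$ from the identity to an embedding $\iota\colon K^+\hookrightarrow\Int K$. The complement of $\iota(\Int K)$ in $X_\sigma$ is a collar on $\Sigma$ with 2-handles attached along normal generators of $\pi_1\Sigma$. It is simply connected, so $\iota\in\E(X_\sigma)$ for all $\sigma\in\Lambda$. Fix also $d\in\B(\Int K)$. We claim that there is a map
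\[
\theta\colon|\Lambda|\times[0,1]\to\E(X),\qquad\theta(-,0)=\iota,\qquad\theta(-,1)=r(d),
\]
which takes $|\sigma|\times[0,1]$ into $\E(X_\sigma)$ for each $\sigma$.

Start with one path from $\iota$ to $r(d)$ in $\E(X)$, used over all of $|\Lambda|$. The pairs $(\E(X),\E(X_\sigma))$ are $k$-connected by $(\mathrm C_{k-1})$ and Step~2. By induction on $\dim\sigma\leq k-1$, we can therefore homotope $\theta$ on the cell $|\sigma|\times[0,1]$ into $\E(X_\sigma)$ rel.\ boundary, extending each homotopy over the higher cells. For $\dim\sigma=k$, the boundary of $|\sigma|\times[0,1]$ is then a $k$-sphere in $\E(X_\sigma)$ that is null homotopic in $\E(X)$. By Step~2 it bounds in $\E(X_\sigma)$, and we redefine $\theta$ on this cell accordingly. This proves the claim.

\emph{Step 4: the null homotopy.} Let $\sigma(t)$ be the open simplex containing $\psi(t)$, and consider
\[
(t,s)\longmapsto E_{\sigma(t),t}\circ\theta(\psi(t),s)\ \in\E(Q).
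\]
For $t\in A_\sigma$ we have $\sigma(t)\subset\sigma$, so we may use $E_{\sigma,t}$ in this formula. It is therefore continuous on each of the finitely many closed sets $A_\sigma\times[0,1]$, and hence everywhere. At $s=0$ it is the family $e_t\iota$, which is homotopic to $e_t$ via $e_t\iota_s$. At $s=1$ it is the family $r(e_td)$, which factors through the weakly contractible space $\B(Q)$. So $t\mapsto e_t$ is null homotopic.
\end{proof}

\subsection{Main proofs}\label{sec:main-proofs}
\begin{proof}[Proof of Theorem~\ref{thm:emb}]
Proposition~\ref{prop:connected} gives $(\mathrm C_0)$. Assume $(\mathrm C_{k-1})$ and let $Q$ be a based manifold. Choose a small 2-sphere $Z\subset Q\sm D$, and distinct points $p_1,p_2,\dots$ on it that converge to a further point $p_\infty$. Put $Q_0=Q\sm\{p_1,p_2,\dots,p_\infty\}$.

The complement of $\Sp^2\vee\Sp^2$ in $\Sp^2\times\Sp^2$ is $\R^4$. So forming the connected sum with $\Sp^2\times\Sp^2$ at $p_g$ fills that puncture with a dual pair $(S_g,G_g)$. We get based manifolds
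\[
Q_0\subset Q_1\subset Q_2\subset\cdots,\qquad Q_{g-1}=Q_g\sm(S_g\cup G_g),
\]
whose union $Q_\infty$ is stable.

By Proposition~\ref{prop:stable}, every class in $\pi_k\E(Q_0)$ dies in $\E(Q_\infty)$. The open sets $U(Q_g)$ exhaust $\E(Q_\infty)$, so by Lemma~\ref{lem:collars}(2) the class dies in some $\E(Q_g)$. Applying Proposition~\ref{prop:destab} $g$ times shows that it was trivial. Thus $\pi_k\E(Q_0)=0$. The surjection $\pi_k\E(Q\sm Z)\to\pi_k\E(Q)$ of Proposition~\ref{prop:onto} factors through this group. Hence $\pi_k\E(Q)=0$, which proves $(\mathrm C_k)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sum}]
Choose a chart $\R^4\subset Q=\Int M$ in which $B$ is a large round ball containing $K^+$ in its interior. Then $B\sm\Int K$ is $\Delta$ minus an open ball, so $M\sm\Int K=M\#\Delta$. Both orientations of the gluing arise from a suitable chart. For $A\subset Q$ let $\Hh(A)$ be the group of homeomorphisms of $M$ fixing $A\cup\partial M$ pointwise. The map in the theorem is the first of the inclusions
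\[
\Hh(B)\subset\Hh(K)\subset\Hh(D).
\]
Their composite is a homotopy equivalence, since $B\sm\Int D$ is a collar. So it suffices to compress any family $\Phi\colon(\D^m,\partial\D^m)\to(\Hh(D),\Hh(K))$, $m\geq0$, into $\Hh(K)$.

Let $e\colon K^+\hookrightarrow Q$ be the inclusion, and let $\E'\subset\E(Q)$ consist of the embeddings that agree with $e$ on $K$. Both spaces are weakly contractible, by Lemma~\ref{lem:collars}(1) and Theorem~\ref{thm:emb}. So there is a homotopy $e_{x,s}$ of maps $(\D^m,\partial\D^m)\to(\E(Q),\E')$ from $e_{x,0}=\Phi_xe$ to $e_{x,1}=e$. Theorem~\ref{thm:IET} gives a continuous family of compactly supported homeomorphisms $h_{x,s}$ of $Q$ with $h_{x,s}=e_{x,s}$ on $K$. The homotopy
\[
\Phi_{x,s}=h_{x,s}\,h_{x,0}^{-1}\,\Phi_x
\]
starts at $\Phi_x$ and agrees with $e_{x,s}$ on $K$. It therefore lies in $\Hh(D)$, and it lies in $\Hh(K)$ if $s=1$ or $x\in\partial\D^m$.
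\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
For $M=\Sp^4$, Theorem~\ref{thm:sum} gives a weak equivalence $\Homeo_\partial(\D^4)\to\Homeo_\partial(\Delta)$. Its domain is contractible by the Alexander trick.
\end{proof}

\section*{Table of notation}
\begin{center}\small
\begin{tabular}{c|l|c}
Symbol & Meaning & Find in\\\hline
$\Delta$, $\Sigma$ & the contractible manifold and its boundary & Sec.~\ref{sec:intro-null}\\
$D\subset K\subset K^+$ & base ball, copy of $\Delta$ in $\R^4$, its collared version & Sec.~\ref{sec:intro-null}\\
$\E(Q)$, $N_e$ & null embeddings, complement of $e(\Int K)$ & Sec.~\ref{sec:intro-null}\\
$(\mathrm C_k)$ & all spaces $\E(Q)$ are $k$-connected & Sec.~\ref{sec:intro-induction}\\
$(S,G)$ & a dual pair of spheres & Sec.~\ref{sec:intro-induction}\\
$\B(Q)$, $r$ & embeddings of $\R^4$, restriction to $K^+$ & Sec.~\ref{sec:first}\\
$U(O)$ & embeddings that are null inside $O$ & Sec.~\ref{sec:first}
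\end{tabular}
\end{center}

\end{document}
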